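# Equidistribution of CM abelian surfaces and of CM points on odd orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Galois orbits of simple CM abelian surfaces equidistribute in the Siegel threefold, under Linnik's splitting condition at one fixed prime. The real quadratic subfield may vary, and the endomorphism ring may have any conductor away from that prime. No hypothesis on zeros of $L$-functions is made. We prove the same for generic CM points on orthogonal Shimura varieties of every odd dimension at least 3. We also determine the distribution of superspecial reductions.

## 1. Introduction

Gross and Zagier counted isomorphisms between reductions of two CM elliptic curves. Goren and Lauter [GL2] extended the count to abelian varieties, in order to understand the primes dividing Igusa invariants and their differences. Their two CM fields must share a real subfield of strict class number one. Behind such counts lies a basic question: how is the Galois orbit of a CM abelian surface distributed in the moduli space $\mathcal A_2$, over $\mathbb C$ and modulo a prime? The equidistribution conjecture [Zh, Conjecture 2.2], which strengthens André–Oort, predicts the answer over $\mathbb C$.

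### Results

**Theorem A.** *Fix a prime $p$. Let $A_i$ be simple principally polarized abelian surfaces over $\overline{\mathbb Q}$, with CM by orders in fields $K_i$, such that $\mathrm{End}(A_i)\otimes\mathbb Z_p\cong\mathbb Z_p^4$. Suppose that the discriminant of the real quadratic order $\mathrm{End}(A_i)\cap K_i^+$ tends to infinity. Then the Galois orbits of the $A_i$, over $\mathbb Q$ or over their reflex fields, equidistribute in $\mathcal A_2(\mathbb C)$ for the invariant probability measure.*

The discriminant condition is necessary. It says that each Humbert surface contains only finitely many $A_i$.

**Theorem B.** *Suppose in addition that $\mathrm{disc}\,K_i^+\to\infty$ and that every $A_i$ has superspecial reduction at a fixed place of $\overline{\mathbb Q}$ above a prime $\ell$. Then the reductions of the conjugates of $A_i$ over its reflex field equidistribute among the superspecial principally polarized surfaces $B/\overline{\mathbb F}_\ell$, with weights*
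$$\mathrm{wt}(B)=\frac{5760}{(\ell-1)(\ell^2+1)\,|\mathrm{Aut}\,B|}.$$
*In particular:*

1. *For any two such sequences, the proportion of pairs of conjugates with isomorphic reductions tends to $\sum_B\mathrm{wt}(B)^2>0$.*
2. *The proportion of conjugates whose genus 2 curve has bad stable reduction at that place tends to $5(\ell-1)/(\ell^2+1)$.*

Part 1 is an asymptotic coincidence formula in $\mathcal A_2$ that needs no common real subfield.

Both theorems follow from a result on orthogonal groups. Let $(V,Q)$ be a nondegenerate rational quadratic space of dimension $2d+1\ge5$ and any signature. Put $(u,v)=Q(u+v)-Q(u)-Q(v)$, $G=\mathrm{SO}(V)$ and $[G]=G(\mathbb Q)\backslash G(\mathbb A)$. Fix a lattice $L$ with $Q(L)\subset\mathbb Z$, and a positive definite majorant $|\cdot|^2$ of $Q$.

Let $T\subset G$ be a maximal $\mathbb Q$-torus, $W=(V^T)^\perp$, and $g\in G(\mathbb A)$. Call $(T,g)$ **admissible** if:

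* $T(\mathbb R)$ preserves the norm $\|v\|=|g_\infty^{-1}v|$;
* $E=\mathrm{End}_T(W)$ is a CM field whose only subfields are $\mathbb Q$, $E$ and its maximal real subfield $F$.

The second condition holds for all primitive quartic CM fields, and for all CM fields with the generic Galois group $(\mathbb Z/2)^d\rtimes S_d$. Put $\Lambda=g_fL$. Let $e$ generate $\Lambda^\vee\cap V^T$, and put $X=|(e,e)|^{1/2}$. The packet $T(\mathbb Q)\backslash T(\mathbb A)g\subset[G]$ carries a natural probability measure.

**Theorem C.** *Let $(T_i,g_i)$ be admissible pairs with $X_i\to\infty$ and packet measures $\mu_i$. Every weak-$*$ limit of the $\mu_i$ is a probability measure. If moreover $g_{i,p}^{-1}T_ig_{i,p}$ is a fixed $\mathbb Q_p$-split torus $T_0$, then every limit is invariant under the image $G(\mathbb A)^+$ of $\mathrm{Spin}(V)(\mathbb A)$.*

**Corollary D.** *Let $V$ have signature $(2d-1,2)$. Consider CM points on a Shimura variety of $G$ whose Mumford–Tate tori give admissible pairs $(T_i,g_i)$ with $X_i\to\infty$. Suppose that $\Lambda_i\otimes\mathbb Z_p$ has a basis of $T_i$-eigenvectors. Then every limit of the uniform measures on their $\mathrm{Gal}(\overline{\mathbb Q}/E_i)$-orbits is a probability measure, and is a multiple of the invariant measure on each connected component.*

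Here $X_i\to\infty$ says that each special divisor contains finitely many of the points. The case $d=10$ covers the moduli spaces of polarized K3 surfaces. We do not remove the splitting condition, and we obtain no rate of convergence.

### Previous results

For the modular curve, equidistribution is due to Linnik [Li] under a splitting condition and to Duke [Du] in general. For a fixed Hilbert modular or quaternionic variety it follows from work of Zhang [Zh], Cohen and Clozel–Ullmo, together with subconvexity [MV]. In $\mathcal A_2$ this treats orbits inside a fixed Humbert surface. Habegger and Pazuki [HP] had to fix the real subfield in their work on bad reduction for exactly this reason. It is also fixed in the theorem of Goren and Lauter on evil primes [GL1].

Products of modular and Shimura curves were treated by Khayutin [Kh2], assuming two split primes and no Siegel zero, and in [ALMW, Sa]. The recent preprint [HKS] treats Hilbert–Kuga–Sato varieties over a fixed totally real field. All these results concern groups built from forms of $\mathrm{SL}_2$, and [Sa] describes the general conjecture as broadly open.

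For absolutely simple groups of higher rank, Einsiedler, Lindenstrauss, Michel and Venkatesh [ELMV] proved equidistribution of packets on $\mathrm{PGL}_3$, and [Kh1] gives entropy bounds on $\mathrm{PGL}_n$. I know of no earlier equidistribution theorem for individual Galois orbits with varying CM field on $\mathcal A_2$, or on an orthogonal Shimura variety of dimension at least 3.

### Method

For $R>0$, $m\in\mathbb Z$ and a compact open set $\Omega\subset L_p$, define the open set
$$U(R,m,\Omega)=\{[h]:\ \exists\,v\in h_fL\setminus0,\ Q(v)=m,\ |h_\infty^{-1}v|<R,\ h_p^{-1}v\in\Omega\}.$$
Let $\omega_m(\Omega)=\lim_k p^k\,\mathrm{vol}\{v\in\Omega:Q(v)\equiv m\bmod p^k\}$, where $\mathrm{vol}\,L_p=1$. Our main estimate needs no splitting condition.

**Theorem E.** *For admissible pairs with $X_i\to\infty$ and any prime $p$,*
$$\limsup_i\mu_i(U(R,m,\Omega))\le C(L,p)\,R^{2d-1}\,\omega_m(\Omega)^{1/2}.$$

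Averaged over a packet, the number of vectors of norm $m$ is a sum of Gross–Zagier type. It counts ideals of $E$ whose relative norm is a bounded element of $F$ with prescribed trace. We bound this sum up to a constant factor. This single bound prevents escape of mass, gives positive entropy, and excludes all intermediate subgroups.

The passage from upper bounds to equidistribution through measure rigidity follows [ELMV]. The use of a sieve in such problems is due to Khayutin [Kh2]. The sieve argument is that of Erdős and Shiu [Sh], and Stark's theorem [St] makes it sharp. We claim no novelty for these tools. What is new is the use of the quadrics $Q=m$, and the estimates of §§3–5, which are uniform in the field and the order.

## 2. Lattices and local densities

In §§2–6 we fix $p,R,m,\Omega$ and consider one admissible pair with $X$ sufficiently large. Implied constants may depend on $L,p,R,m,\Omega,\varepsilon$. Those in $\ll_0$ depend only on $L$ and $p$. Constants called $C$ depend only on $d$. Put $\psi(t)=\exp(2\pi it)$ and $\varphi(t)=\exp(-\pi t^2)$.

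### Notation

Let $\pi$ be the orthogonal projection to $V^T$. Put $w(v)=v-\pi v$ and $x(v)=(v,e)$. The map $x:\Lambda\to\mathbb Z$ is onto, and we write $\Lambda_x$ for its fibres. With $D_L=[L^\vee:L]$, the lattice $\Lambda_0=\Lambda\cap W$ has discriminant $D_LX^2$. A generator $e'$ of $\Lambda\cap V^T$ has $\|e'\|\asymp X$ and $|x(e')|\asymp X^2$.

The space $W$ is a line over $E$, and $T$ is the norm one torus of $E/F$. There is a Hermitian form $\mathsf h$ on $W$ such that $Q=\mathrm{Tr}\,\nu$, where $\nu(w)=\mathsf h(w,w)$ and $\mathrm{Tr}=\mathrm{Tr}_{F/\mathbb Q}$. Write $\langle w,w'\rangle=\mathrm{Tr}_{E/F}\mathsf h(w,w')$ and $\nu(v)=\nu(w(v))$. Then
$$\|v\|^2=\frac{x(v)^2}{2X^2}+\sum_{\sigma:F\to\mathbb R}|\sigma\nu(v)|.$$
Let $\mathfrak d$ be the different of $F$, let $\mathfrak D$ be that of $E/F$, and let $\chi$ be the character of $E/F$. The letter $N$ denotes absolute norm, and $|\xi|=\max_\sigma|\sigma\xi|$.

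An element $s=(\theta,\xi)\in\mathbb Q\times F$ acts self-adjointly on $V^T\oplus W$. Put $\|s\|=\max(|\theta|,|\xi|)$ and
$$Q_s(v)=\tfrac12(sv,v)=\theta Q(\pi v)+\mathrm{Tr}(\xi\nu(v)).$$
We measure the size of the packet by
$$H=\min\{\|s\|:\ s\Lambda\subset\Lambda,\ \xi\notin\mathbb Q\}.$$

Choose $n_0$ such that $\Omega$ is a union of cosets of $p^{n_0}L_p$, and put $q=D_Lp^{n_0}$. For an $O_E$-lattice $P$, write $\nu(P)$ for the fractional ideal generated by the values of $\nu$. Define
$$P=O_E\,w(\Lambda),\qquad \mathfrak f=q\,\mathfrak d^{-1}\nu(P)^{-1},\qquad M=\mathfrak fP.$$
Then $\mathsf h(P,M)=q\mathfrak d^{-1}O_E$, so $M=q\mathfrak DP^\vee$. Since $qP^\vee\subset p^{n_0}\Lambda_0\subset P$, we have
$$M\subset p^{n_0}\Lambda_0,\qquad \mathfrak D\mid\mathfrak fO_E,\qquad \nu(M)=q\mathfrak f\mathfrak d^{-1}.$$

**Lemma 1.** *Each of $X$, $D_E$ and $N\mathfrak f$ is $\ll H^C$. In particular $H\to\infty$.*

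*Proof.* Let $s=(\theta,\xi)$ attain $H$. By admissibility $\xi$ is an algebraic integer generating $F$. So $D_F$ and $i=[O_F:\mathbb Z[\xi]]$ are $\ll H^C$. Let $f$ be the minimal polynomial of $\xi$. Then $f(s)=f(\theta)\pi$ is nonzero and preserves $\Lambda$. Hence $f(\theta)/(e,e)\in\mathbb Z$ and $X^2\le(2H)^d$.

The $O_F$-lattice $\Lambda^*=iO_F\Lambda_0\subset\Lambda_0$ has discriminant $\ll H^C$. It is locally free of rank one over its multiplier ring $O_F+\mathfrak cO_E$, so its discriminant equals $N(\nu(\Lambda^*)\mathfrak d)^2N\mathfrak c^2N\mathfrak D$. The ideal $2\nu(\Lambda^*)\mathfrak d$ is integral. Thus $N\mathfrak c$, $N\mathfrak D$ and $D_E$ are $\ll H^C$.

Finally $kP\subset\Lambda_0$ for $k=x(e')\,i\,N\mathfrak c$. So $k^2P\subset P^\vee$, and $\mathfrak fO_E$ divides $qk^2\mathfrak D$. ∎

Fix $Y=H^{C}$ with $C$ so large that $Y$ exceeds $D_E$ and $H^dN(q\mathfrak f\mathfrak d)$.

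**Lemma 2.** $\prod_{\ell\le Y}\prod_{\mathfrak p\mid\ell}(1-\chi(\mathfrak p)/N\mathfrak p)^{-1}\ll_0L(1,\chi)$.

*Proof.* By [St, Lemmas 3 and 8] there is $c=c(d)>0$ with the following property. The function $\zeta_E$ has at most one zero, counted with multiplicity, in $|s-1|\le c/\log D_E$, and such a zero is a zero of $\zeta_k$ for a quadratic subfield $k\subset E$. The only possible $k$ is $F$. Hence $L(s,\chi)=\zeta_E/\zeta_F$ has no zero in this disc.

Put $\sigma_1=1+1/\log Y$. For $1\le\sigma\le\sigma_1$ the Hadamard product gives
$$\frac{L'}{L}(\sigma,\chi)=\sum_\rho\mathrm{Re}\frac1{\sigma-\rho}+O_d(\log Y).$$
The terms are positive. By the zero-free disc, each is $\ll_0$ its value at $\sigma_1$, where the sum is $\ll_0\log Y$ by the Euler product. Integrating gives $L(\sigma_1,\chi)\ll_0L(1,\chi)$. The product in the lemma is comparable to $L(\sigma_1,\chi)$ by Mertens' estimates. ∎

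### Contents

The **content** of $v\in\Lambda$ is the divisor
$$\mathfrak a=(O_Ew(v)+M)P^{-1}$$
of $\mathfrak fO_E$. It depends only on $\gamma=v+M$. Put $w=w(v)$ and $\mathfrak j=q(\mathrm{Tr}_{E/F}\mathfrak a+\mathfrak f)$. Then
$$\mathfrak j\mathfrak d^{-1}=\langle w,M\rangle+\nu(M),\qquad 2qN\mathfrak a\in\mathfrak j.$$
So $\nu(\gamma)$ is defined modulo $\mathfrak j\mathfrak d^{-1}$. Call a prime $\mathfrak p$ of $F$ **quadratic** if $\mathfrak a\subset\mathfrak f\mathfrak D^{-1}$ locally at $\mathfrak p$, and **linear** otherwise.

Push the Haar probability measure of $w+M_\mathfrak p$ forward by $\nu$. Let $Z_\mathfrak p$ be its density relative to the Haar probability measure of $\nu(w)+(\mathfrak j\mathfrak d^{-1})_\mathfrak p$.

**Lemma 3.** *Let $\mathfrak p\mid\ell$.*

* (a) *If $\mathfrak p$ is linear, then $Z_\mathfrak p=1$.*
* (b) *If $\mathfrak p$ is quadratic and unramified in $E$, then $w\in M_\mathfrak p$ and $Z_\mathfrak p(\nu)=(1-\chi(\mathfrak p)/N\mathfrak p)\sum_{i=0}^k\chi(\mathfrak p)^i$, where $k=\mathrm{ord}_\mathfrak p(\nu\mathfrak d\mathfrak j^{-1})$.*
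* (c) *If $\mathfrak p$ is quadratic and ramified in $E$, then $\mathfrak p\mid2N\mathfrak a$ and $Z_\mathfrak p\le2$. Moreover $Z_\mathfrak p$ is invariant under multiplication of $\nu$ by $1+16\ell^2O_{F,\mathfrak p}$.*

*Proof.* The prime is linear exactly when $\langle w,M_\mathfrak p\rangle\not\subset\nu(M_\mathfrak p)$. In that case the polynomial $u\mapsto\langle w,u\rangle+\nu(u)$ on $M_\mathfrak p$, divided by a generator of $\mathfrak j\mathfrak d^{-1}$, reduces to a nonzero linear form. Hensel's lemma gives (a).

At a quadratic prime we have $w\in\mathfrak D^{-1}M_\mathfrak p$ and $\mathfrak j\mathfrak d^{-1}=\nu(M)$ locally. Thus (b) is the usual density of the norm form.

In (c), Haar measure on $W_\mathfrak p$ giving $M_\mathfrak p$ mass one pushes forward to density 2 on one norm class and 0 on the other. So $Z_\mathfrak p\le 2$. Multiplication by $1+8\ell^2O_{F,\mathfrak p}$ preserves $w+M_\mathfrak p$, and squaring gives the invariance. If $\ell$ is odd, the integral ideal $\mathfrak f\mathfrak D^{-1}$ has odd valuation above $\mathfrak p$, so $\mathfrak p\mid N\mathfrak a$. ∎

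Put $Z_\ell=\prod_{\mathfrak p\mid\ell}Z_\mathfrak p$ and $Z_\gamma=\prod_{\ell\le Y}Z_\ell$. The ideal $\nu\mathfrak f\mathfrak d$ is integral for all $\nu$ in question. Lemmas 1 and 3 and the divisor bound therefore give
$$Z_\gamma(\nu)\ll H^\varepsilon\qquad(0<|\nu|\le H).\tag{1}$$

### The counting formula

Let $t\in T(\mathbb A_f)$ and $v\in t\Lambda$. Then $x(v)\in\mathbb Z$, and $t^{-1}v\in\gamma+M\otimes\widehat{\mathbb Z}$ for a unique $\gamma\in\Lambda/M$. We call $\gamma$ the class of $v$. Probabilities and expectations over the packet refer to $t\in T(\mathbb Q)\backslash T(\mathbb A_f)$.

**Lemma 4.** *Let $\gamma\in\Lambda/M$ and $0<|\nu|\le H$. The expected number of $v\in t\Lambda$ of class $\gamma$ with $\nu(v)=\nu$ is zero unless $\nu\in\nu(\gamma)+\mathfrak j\mathfrak d^{-1}$. In that case it is*
$$\ll_0\frac{N\mathfrak j\;Z_\gamma(\nu)}{X\sqrt{D_F}\,[\Lambda_0:M]}.$$

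*Proof.* The rational vectors with given $x$ and $\nu$, if there are any, form one free $T(\mathbb Q)$-orbit. So the expectation unfolds to a product of local orbital integrals, divided by the volume of $T(\mathbb Q)\backslash T(\mathbb A_f)$.

Give $W_\mathfrak p$ its self-dual measure $dw$. Give $F_\mathfrak p$ the measure $d\nu$ for which $\mathfrak d_\mathfrak p^{-1}$ has mass one. On $T_\mathfrak p$ use $(1-\chi(\mathfrak p)/N\mathfrak p)^{-1}dw/d\nu$. The maximal compact subgroup then has mass 1 at unramified primes and $2N\mathfrak D_\mathfrak p^{-1/2}$ at ramified primes. Since $T$ has Tamagawa number 2 [On], the total volume is $c(d)\sqrt{D_F}\,L(1,\chi)$.

The set $M\otimes\widehat{\mathbb Z}$ has volume $(D_L^{1/2}X[\Lambda_0:M])^{-1}$. By the definition of $Z_\mathfrak p$, the product of the orbital integrals is this volume times $N\mathfrak j\,Z_\gamma(\nu)$ times the product in Lemma 2. The primes above $Y$ contribute 1. Now apply Lemma 2. ∎

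## 3. A theta sum

Let $\Lambda'\subset\Lambda$ be a sublattice of finite index containing $p^{n_0}e'$. Let $v_*\in\Lambda$ and $R_1>0$, and put $X_1=R_1X$. For $s=(\theta,\xi)$ define
$$\Theta(s)=\frac1{X_1}\sum_{x\in\mathbb Z}\varphi(x/X_1)\ \operatorname*{avg}_{v\in\Lambda_x}\ 1_{v_*+\Lambda'}(v)\,\psi(Q_s(v)).$$
The function being averaged is periodic. Put $D(s)=[\Lambda:\{v\in\Lambda:sv\in\Lambda\}]$, and define $D_0$ in the same way for $\xi$ acting on $\Lambda_0$.

**Lemma 5.** *Uniformly in $\Lambda',v_*,R_1$ and $s$,*
$$|\Theta(s)|^2\ll\frac1{R_1XD_0}+\frac1{R_1^2\max(D_0,X^2)}+\sup_{\theta'\in\mathbb Q}\frac1{D(s+\theta'\pi)(1+R_1^2|\theta'|)}.$$

*Proof.* Put $I=[\Lambda:\Lambda']$, $K=\{u\in\Lambda'\cap W:su\in\Lambda'^\vee\}$ and $J=I[\Lambda_0:K]$. Since $[\Lambda'^\vee:\Lambda]=D_LI$, we have $D_0\ll J$.

Choose $M'\subset K$ of finite index under which the summand is periodic. Expand $|\Theta|^2$ as a sum over pairs $v,v+u$ modulo $M'$. The phase is $Q_s(u)+(su,v)$. By Poisson summation on $\Lambda'/M'$, the sum over $v$ is
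$$\ll\frac{X_1[\Lambda_0:M']}{I}\sum_{\lambda\in\mathbb Q:\ su+\lambda e\in\Lambda'^\vee}\exp\Big(-\frac\pi2\Big(\frac{x(u)^2}{X_1^2}+\lambda^2X_1^2\Big)\Big).$$
The pairs $(x(u),\lambda)$ that occur form a discrete subgroup $\mathcal L\subset\mathbb Q^2$, and each comes from $[K:M']$ classes $u$. The determinant of any two of them is an integer, because
$$x(u)\lambda'-x(u')\lambda=(su'+\lambda'e,u)-(su+\lambda e,u').$$
Let $(x_1,\lambda_1)\in\mathcal L\setminus0$, coming from $u_1$, minimize $\delta=\max(|x_1|/X_1,|\lambda_1|X_1)$. Counting points of a plane lattice of covolume at least one gives
$$|\Theta|^2\ll(X_1J)^{-1}(1+\delta^{-1}).$$
The summand 1 gives the first term of the lemma.

Suppose $x_1=0$. Pairing $su_1+\lambda_1e$ with $p^{n_0}e'$ gives $|\lambda_1|\gg X^{-2}$. Also $[\Lambda_0:K]u_1\in K$, so $J\lambda_1\in\mathbb Z$. Thus $|\lambda_1|^{-1}\ll\min(X^2,J)$, which gives the second term.

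Suppose $x_1\ne0$, and put $\theta'=\lambda_1(e,e)/x_1$. Then $s+\theta'\pi$ maps $K+\mathbb Zu_1$ into $\Lambda'^\vee$. Hence $D(s+\theta'\pi)\ll|x_1|J$. Since $X_1\delta=|x_1|\max(1,R_1^2|\theta'|)$, we get the third term. ∎

**Lemma 6.**

* (a) *If $R_1=R$, $\|s\|\ll1$ and $\xi\notin\mathbb Q$, then $\Theta(s)\ll H^{-1/4}$.*
* (b) *Let $R_1\ge1$ and $\xi\ne0$. Write $\xi O_F=\mathfrak u\mathfrak q^{-1}$ with coprime integral ideals, and let $\Delta$ be the numerator of $X^2$. Then*
$$\Theta(0,\xi)\ll\frac1{N\mathfrak q}\Big(R_1^{-1/2}+\frac{N(\mathfrak u+\Delta O_F)}X\Big).$$

*Proof.* (a) Put $s'=s+\theta'\pi$. Both $x(e')D_0\cdot(0,\xi)$ and $D(s')s'$ preserve $\Lambda$. By the definition of $H$, we get $X^2D_0\gg H$ and $D(s')(1+|\theta'|)\gg H$. Apply Lemma 5.

(b) Let $s'=(\theta',\xi)$. By the Smith normal form, $D(s')$ clears the denominators of all minors of $s'$. Gauss's lemma, applied to the characteristic polynomial, shows that $\mathrm{den}(\theta')N\mathfrak q^2$ divides $D(s')$. Likewise $N\mathfrak q^2$ divides $D_0$. So every term in Lemma 5, except the one with $\theta'=0$, is $\ll R_1^{-1}N\mathfrak q^{-2}$.

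For $\theta'=0$, write $D(s')=kN\mathfrak q^2$. The adjugate of $s'$ is $N(\xi)^2\pi$, so $kN\mathfrak u^2\pi$ preserves $\Lambda$. Hence $\Delta\mid kN\mathfrak u^2$. Comparing valuations gives $k\ge\Delta/N(\mathfrak u+\Delta O_F)^2$. ∎

## 4. Vectors of large content

Put $\kappa=1/(200d)$, $\eta=\kappa/(100d)$ and $z=H^\kappa$. As $X$ is large, every nonzero $v\in t\Lambda$ with $\|v\|\le R$ has $\nu(v)\ne0$.

**Proposition 7.** *The probability that $t\Lambda$ contains a nonzero vector with $\|v\|\le R$ and content of norm greater than $H^\eta$ tends to zero.*

*Proof.* There are $\ll H^\varepsilon$ possible contents, so it suffices to save a fixed power of $H$ for each content $\mathfrak a$. Let $\Lambda'=\{v\in\Lambda:w(v)\in\mathfrak aP\}$, of index $I$. It contains $M$ and $e'$. Since $w(\Lambda)$ generates $P$, the integer $I$ lies in $\mathfrak a$. So $I\ge H^{\eta/2d}$. Take $R_1=H^{\eta/16d^2}$.

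Suppose $t\Lambda'$ contains a nonzero $v$ with $\|v\|\le R$. It then contains all vectors
$$kv+je',\qquad1\le k\le R_1,\quad0\le j\le R_1/X.$$
These are $\gg R_1(1+R_1/X)$ vectors of length $\ll R_1$ with $\nu\ne0$.

We bound the expected number $\mathcal N$ of such vectors by Lemma 4 and (1). Majorize the condition $|\nu|\ll R_1^2$ by $\Phi(\nu/R_1^2)$, where $\Phi\ge0$ is a Schwartz function on $\mathbb R^d$ with compactly supported Fourier transform. As $v$ runs through a class $\gamma$, the value $\nu(v)$ is uniformly distributed on $\nu(\gamma)+\mathfrak j\mathfrak d^{-1}$ modulo $\nu(M)$. Poisson summation over the cosets of $\nu(M)=q\mathfrak f\mathfrak d^{-1}$ therefore gives
$$\mathcal N\ll H^\varepsilon R_1^{2d+1}\sum_{\xi\in(q\mathfrak f)^{-1},\ |\xi|\ll R_1^{-2}}|\Theta(0,\xi)|.$$

The index $i_0=[\mathbb Z:x(\Lambda')]$ is $\ll\min(I,X^2)$. So the term $\xi=0$ is $\ll I^{-1}(1+i_0/X_1)\ll I^{-1/2}$.

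Group the other terms by $\mathfrak q\mid q\mathfrak f$ and $\mathfrak u_0=\mathfrak u+\Delta O_F$. There are $\ll H^\varepsilon$ groups. Distinct elements of a fractional ideal $\mathfrak b$ are at distance at least $N\mathfrak b^{1/d}$. Hence each group has $\ll R_1^{-2d}N\mathfrak q/N\mathfrak u_0$ elements. Lemma 6(b) now yields
$$\mathcal N\ll H^\varepsilon R_1\big(R_1^{2d}I^{-1/2}+R_1^{-1/2}+X^{-1}\big).$$
Dividing by $R_1(1+R_1/X)$ bounds the probability by $H^\varepsilon(R_1^{2d}I^{-1/2}+R_1^{-1/2})$. This is the required saving. ∎

## 5. Vectors of small content

Consider the classes $\gamma\in\Lambda/M$ that lie in $g_p\Omega$ at $p$ and have $N\mathfrak a\le H^\eta$. Partition them according to three data:

* the content $\mathfrak a$;
* the residue of $\gamma$ modulo $p^{n_0}\Lambda$;
* the residues of $w(\gamma)$ modulo $M_\mathfrak p$ at the quadratic primes.

By Lemma 3 there are $\ll H^{\eta+\varepsilon}$ parts. Fix one part $\mathcal C$. The ideal $\mathfrak j$, the set of quadratic primes, and the functions $Z_\mathfrak p$ at those primes are the same for all $\gamma\in\mathcal C$. Put
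$$r=2qN\mathfrak a\prod_{\ell\le\eta\log H}\ell .$$
Then $r\le H^{3\eta}$ and $r\in\mathfrak j$. The condition $Q(v)=m$ restricts $\nu$ to the affine lattice
$$\mathcal X_\gamma=\{\nu\in\nu(\gamma)+\mathfrak j\mathfrak d^{-1}:\mathrm{Tr}\,\nu=m-Q(\pi\gamma)\}.$$
Let $\mathbb E_\gamma$ and $\mathbb P_\gamma$ refer to Haar probability measure on its profinite completion. The components at different rational primes are independent. Let $c_\gamma\le r$ be the positive generator of $\mathrm{Tr}(\mathfrak j\mathfrak d^{-1})$ if $\mathcal X_\gamma\neq\emptyset$, and let $c_\gamma=0$ otherwise.

A **test function of modulus $b\in\mathbb N$** is a function of the components $\nu_\mathfrak p$ at the quadratic primes $\mathfrak p\mid b$ that is invariant under translation by $b\mathfrak d^{-1}$.

Write $\nu^0=\nu-\mathrm{Tr}(\nu)/d$. Fix a Schwartz function $\Phi\ge0$ on the trace zero hyperplane of $\mathbb R^d$, with $\widehat\Phi$ compactly supported and $\Phi(\nu^0)\ge1$ for $|\nu|\le1$. Define
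$$\Sigma(\Psi)=\frac{N\mathfrak j}{X\sqrt{D_F}[\Lambda_0:M]}\sum_{\gamma\in\mathcal C}\varphi\Big(\frac{x(\gamma)}{RX}\Big)\sum_{\nu\in\mathcal X_\gamma}\Psi(\nu)\Phi(\nu^0/R^2).$$

**Lemma 8 (level of distribution).** *If $\Psi$ is a test function of modulus $b$ with $|\Psi|\le1$, then*
$$\Sigma(\Psi)=\frac{\widehat\Phi(0)R^{2d-2}}{\sqrt d\,X[\Lambda_0:M]}\sum_{\gamma\in\mathcal C}\varphi\Big(\frac{x(\gamma)}{RX}\Big)c_\gamma\,\mathbb E_\gamma\Psi+O\big((br)^{3d}H^{-1/5}\big).$$

*Proof.* Let $\mathfrak c$ be an integral ideal, $\nu_*\in F$ and $\tau\in\mathrm{Tr}\,\nu_*+\mathbb Z$. Poisson summation on the trace zero hyperplane gives
$$\sum_{\substack{\nu\in\nu_*+\mathfrak c\mathfrak d^{-1}\\ \mathrm{Tr}\,\nu=\tau}}\Phi(\nu^0/R^2)=\frac{R^{2d-2}\sqrt{D_F}}{\sqrt d\,N\mathfrak c}\sum_{\xi\in\mathfrak c^{-1}/\mathbb Z}\widehat\Phi(R^2\xi^0)\,\psi\Big(\mathrm{Tr}(\xi\nu_*)-\frac{\tau\,\mathrm{Tr}\,\xi}d\Big).\tag{2}$$
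The sum over rational translates of $\xi$ detects whether the left side is an empty sum.

Let $\mathfrak b$ be the part of $bO_F$ at the quadratic primes. Split $\Psi$ according to the $N\mathfrak b$ residues of $\nu$ modulo $\mathfrak b\mathfrak j\mathfrak d^{-1}$ at the primes dividing $\mathfrak b$. Apply (2) with $\mathfrak c=\mathfrak b\mathfrak j$. The terms with $\xi\in\mathbb Q$ give the stated main term. For each residue there are $\ll N(\mathfrak b\mathfrak j)$ other nonzero terms, and we may represent them by elements with $|\xi|\ll1$.

Fix a residue and such a $\xi\notin\mathbb Q$, and sum over $\gamma$. Möbius inversion on the content writes the indicator of $\mathcal C$ as a signed sum of $\ll H^\varepsilon$ indicators of cosets $v_*+\Lambda''$. On each coset the content is divisible by $\mathfrak a$. Moreover $\Lambda''\supset M+\mathbb Zp^{n_0}e'$, and $w(\Lambda'')\subset M_\mathfrak p$ at every quadratic prime. Put
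$$\Lambda'=\{u\in\Lambda'':w(u)\in\mathfrak bM_\mathfrak p\text{ for all }\mathfrak p\mid\mathfrak b\}.$$
Then $\Lambda'/\mathfrak bM\to\Lambda''/M$ is bijective, so we may represent the classes $\gamma$ by $v\in(v_*+\Lambda')/\mathfrak bM$.

For these $v$, the value $\nu(v)$ is constant modulo $\mathfrak b\mathfrak j\mathfrak d^{-1}$ at the primes dividing $\mathfrak b$. We can therefore take $\nu_*=\nu(v)+\beta$, with $\beta\in\mathfrak j\mathfrak d^{-1}$ independent of $v$. Since $\tau=m-Q(\pi v)$, the phase in (2) is a constant times $\psi(Q_s(v))$, where $s=(\mathrm{Tr}(\xi)/d,\xi)$. The weighted sum over $v$ thus has absolute value $RX[\Lambda_0:M]N\mathfrak b^2|\Theta(s)|$. Lemma 6(a) finishes the proof. ∎

**Lemma 9 (sieve majorant).** *There is a function $\Psi^+\ge0$, depending only on $\mathcal C$, with the following properties. It is a sum of $\ll z^3$ test functions, each of modulus at most $z^5$ and of size $\ll H^\varepsilon$. For every $\gamma\in\mathcal C$ with $\mathcal X_\gamma\ne\emptyset$,*
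$$Z_\gamma(\nu)\le\Psi^+(\nu)\quad(\nu\in\mathcal X_\gamma,\ 0<|\nu|\le R^2),\qquad \mathbb E_\gamma\Psi^+\ll_0\mathbb E_\gamma Z_\gamma+z^{-1/4d}.$$

*Proof.* For $\ell\le Y$, let $k_\ell$ be the maximum of 0 and the numbers $\mathrm{ord}_\mathfrak p(\nu\mathfrak d)$ over the quadratic $\mathfrak p\mid\ell$. Write $n=\prod\ell^{k_\ell}=n_1n_2$, with $n_1\mid r^\infty$ and $(n_2,r)=1$. We have $n\le Y$ when $0<|\nu|\le R^2$.

The trace zero part of $\mathfrak d^{-1}$ is not contained in $\mathfrak p\mathfrak d^{-1}$. Otherwise duality would give $\mathfrak p^{-1}\subset O_F+\mathbb Q$. This would force $\mathfrak p=\ell O_F$ with $\mathfrak p^{-1}/O_F$ cyclic, which is impossible for $d\ge2$. Translating $\mathcal X_\gamma$ by multiples of $r\nu_0$, with $\nu_0\in\mathfrak d^{-1}\setminus\mathfrak p\mathfrak d^{-1}$ of trace zero, shows that
$$\mathbb P_\gamma(k_\ell\ge k)\le d\,\ell^{\,\mathrm{ord}_\ell r-\lceil k/d\rceil}.\tag{3}$$

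*Exceptional points.* Call $\nu$ exceptional in two cases.

* If $n_1>z$, then $b\mid n$ for some $b\mid r^\infty$ with $z<b\le zr$. There are $\ll H^\varepsilon$ such $b$.
* If $\ell^{k_\ell}>z^{1/2}$ for some $\ell\nmid r$ with $\ell\le z^{1/10d}$, then $b\mid n$ for the least power $b$ of $\ell$ exceeding $z^{1/2}$.

By (1), $Z_\gamma$ is majorized at exceptional points by $O(H^\varepsilon)\sum_b1_{b\mid n}$, summed over all these $b$. By (3) this function has mean
$$\ll H^{\varepsilon}\big(rz^{-1/d}+z^{-2/5d}\big),$$
which is at most $z^{-1/4d}$ for large $H$.

*The other points.* For $\ell\nmid r$, Lemma 3 gives $Z_\ell=\beta_\ell f_\ell$. Here $\beta_\ell=1+O_d(1/\ell)$ is constant, $0\le f_\ell\le(k_\ell+1)^d$, and $f_\ell=1$ when $k_\ell=0$. Write $Z_\gamma=Z'\beta f$, where $Z'=\prod_{\ell\mid r}Z_\ell$, $\beta=\prod\beta_\ell$ and $f=\prod f_\ell$.

Multiply the exact prime power divisors of $n_2$ in increasing order of the primes. Let $a$ be the last partial product that is at most $z$. Let $\ell_0$ be the next prime factor, or $\infty$ if $a=n_2$. Let $u\ge u_0=10d$ be the least integer with $z^{1/u}<\ell_0$. Then $n_2/a$ has no prime factor up to $z^{1/u}$, so it contributes at most $C^u$ to $f$.

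If $u>u_0$, then $\eta\log H<\ell_0\le z^{1/(u-1)}$. In that case $a>z^{1/2}$, because $\nu$ is not exceptional, and all prime factors of $a$ are at most $z^{1/(u-1)}$. Let $\mathcal A(u)$ be the set of $a\le z$ prime to $r$ with these two properties. Let $\mathcal A(u_0)$ consist of all $a\le z$ prime to $r$. Only $u\ll\log H/\log\log H$ occur, so $C^u\ll H^\varepsilon$.

Let $\lambda_b$ be the upper bound beta sieve weights of dimension $d$ and level $z$ for the primes $\ell\le z^{1/u}$ with $\ell\nmid ar$. They satisfy $|\lambda_b|\le1$ and do not depend on $\gamma$. At non-exceptional points $Z_\gamma$ is at most the nonnegative function
$$Z'1_{n_1\le z}\ \beta\sum_uC^u\sum_{a\in\mathcal A(u)}\Big(\prod_{\ell^k\|a}f_\ell1_{k_\ell=k}\Big)\sum_{b\mid n}\lambda_b.\tag{4}$$
Split (4) according to $n_1,u,a,b$. By Lemma 3, each term is a test function of modulus $16n_1r^2a^2b\le z^5$ and size $\ll H^\varepsilon$. Let $\Psi^+$ be the sum of (4) and the exceptional majorant.

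*The mean of (4).* By (3), the densities $g(\ell)=\mathbb P_\gamma(k_\ell>0)$ are at most $d/\ell\le\frac12$ for $\ell\nmid r$. The fundamental lemma [FI, Lemma 6.8] bounds the mean of the sieve sum by $O_d(1)\prod(1-g(\ell))$, over the sifted primes. Extending the product to all $\ell\le Y$ with $\ell\nmid ar$ costs a factor $O_d(u^d)$. So the mean of (4) is
$$\ll_0\beta\,\mathbb E_\gamma Z'\ \sum_uC^uu^d\ \mathbb E_\gamma\big[f\,1_{n_2\in\mathcal A(u)}\big].$$
For $u=u_0$ the last expectation is at most $\mathbb E_\gamma f$.

For $u>u_0$, put $y=z^{1/(u-1)}$ and $\delta=B/\log y$, where $B$ is a large constant. For $\ell\le y$ with $\ell\nmid r$, we have $\mathbb E_\gamma f_\ell\ge\frac12$ and $\ell>\eta\log H$. So (3) gives
$$\mathbb E_\gamma[f_\ell\,\ell^{\delta k_\ell}]\le\big(1+O_{B,d}(\delta\log\ell/\ell)\big)\,\mathbb E_\gamma f_\ell.$$
The product of the factors in parentheses over $\ell\le y$ is $O_{B,d}(1)$. Rankin's trick now bounds the expectation by
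$$O_{B,d}(z^{-\delta/2})\,\mathbb E_\gamma f=O_{B,d}(\exp(-B(u-1)/2))\,\mathbb E_\gamma f.$$
Choose $B=B(d)$ so that the sum over $u$ converges. The result is $\ll_0\beta\,\mathbb E_\gamma Z'\,\mathbb E_\gamma f=\mathbb E_\gamma Z_\gamma$. ∎

## 6. Proof of Theorem E

Define the local densities
$$\delta_\ell(x)=\lim_k\ell^k\,\mathbb P_{v\in\Lambda_x}\big(Q(v)\equiv m\bmod\ell^k\big),$$
with the additional condition $v\in g_p\Omega$ when $\ell=p$.

The group $\Lambda_0^\vee/\Lambda_0$ has the cyclic subgroup $w(\Lambda)/\Lambda_0$, of index dividing $D_L$. So the normalized primitive Gauss sums of $Q$ on $\Lambda_x$ modulo $\ell^k$ are $\ll_0\ell^{-k(2d-1)/2}\le\ell^{-3k/2}$. The same holds on cosets of $p^{n_0}\Lambda_0$, with a constant depending on $n_0$. Hence the limits exist uniformly in $x$ and in the packet, and $\delta_\ell(x)\ll_01$.

Push the measure on $\Lambda_x$, with the condition at $p$, forward by $\nu$ to $F\otimes\mathbb Q_\ell$. Its density is locally constant away from $N\nu=0$, which is a null set in the hyperplane $\mathrm{Tr}\,\nu=m-Q(\pi v)$. By Fatou's lemma, the integral of the density over this hyperplane is at most $\delta_\ell(x)$. Here the trace zero part of $\mathfrak d^{-1}$ has mass one, so the completion of $\mathcal X_\gamma$ has mass $c_\gamma/N\mathfrak j$. Taking the product over $\ell\le Y$ gives
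$$\frac1{[\Lambda_0:M]}\sum_{\gamma\in\Lambda_x/M,\ \gamma\in g_p\Omega}c_\gamma\,\mathbb E_\gamma Z_\gamma\le\delta_p(x)\,\mathfrak S(x),\qquad\mathfrak S(x)=\prod_{\ell\le Y,\ \ell\ne p}\delta_\ell(x).$$

By Proposition 7 and Lemmas 4 and 9, the packet measure of $U(R,m,\Omega)$ is $\ll_0\sum_{\mathcal C}\Sigma(\Psi^+)+o(1)$. Apply Lemma 8. The errors total
$$\ll H^{\eta+\varepsilon}z^3(z^5r)^{3d}H^{-1/5}+rz^{-1/4d}=o(1).$$
We obtain
$$\mu_i(U(R,m,\Omega))\ll_0R^{2d-1}\,\mathrm{Av}(\delta_p\,\mathfrak S)+o(1),\tag{5}$$
where $\mathrm{Av}$ denotes summation over $x\in\mathbb Z$ against $(RX)^{-1}\varphi(x/RX)$.

The $k$-th approximation to $\delta_p$ is periodic in $x$ modulo $p^k$ for $k\ge n_0$. Uniform convergence therefore gives $\mathrm{Av}(\delta_p)\to\omega_m(\Omega)$. Since $\delta_p^2\ll_0\delta_p$, Cauchy–Schwarz reduces the theorem to
$$\mathrm{Av}(\mathfrak S^2)\ll_01+o(1).$$

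Put $N_x=D_L(x^2-2m(e,e))\in\mathbb Z$, and let $\chi_W$ be the discriminant character of $W$. For $\ell\nmid2pD_L$ there are three cases.

* If $\ell\nmid(e,e)$, then $\Lambda_0$ is unimodular at $\ell$. Evaluating the Gauss sums gives $\delta_\ell=1+1_{\ell\mid N_x}\,\chi_W(\ell)\ell^{1-d}+O_d(\ell^{-2})$.
* If $\ell\mid(e,e)$ and $\ell\nmid x$, then modulo $\ell$ the vector $e$ lies in $\Lambda_0$, and $Q$ is linear and nonconstant in that direction. So $\delta_\ell=1$.
* If $\ell\mid(e,e)$ and $\ell\mid x$, then $\ell\mid N_x$. Modulo $\ell$ the quadric has rank $2d-1$ and density $1+O(\ell^{1-d})$. The Gauss sums with $k\ge2$ add $O(1/\ell)$.

Consequently, for $N_x\ne0$,
$$\mathfrak S(x)^2\ll_0\sum_{b\mid N_x}\frac{C^{\omega(b)}}b,$$
where $b$ is squarefree and prime to $2D_L$, and $\omega(b)$ counts its prime factors. The terms with $b>X^{1/2}$ contribute $o(1)$ to the average, by the divisor bound. For smaller $b$, the polynomial $N_x$ has at most $2^{\omega(b)}$ roots modulo $b$. These terms contribute $\ll_0\sum_b(2C)^{\omega(b)}b^{-2}\ll_01$.

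At most two values of $x$ have $N_x=0$, and for them $\mathfrak S(x)\ll X^\varepsilon$. This is immediate if $d\ge3$. If $d=2$, write $E=F(\sqrt\alpha)$. The discriminant of $W$ is $N\alpha$ modulo squares, and this is not a square because $E$ is not biquadratic. So $\chi_W$ is nonprincipal of conductor $\ll X^2$, and
$$\prod_{\ell\le Y}(1+\chi_W(\ell)/\ell)\asymp L(1+1/\log Y,\chi_W)\ll\log X.$$
These values of $x$ therefore contribute $o(1)$. Theorem E follows from (5). ∎

## 7. Proof of Theorem C

Let $\mu$ be a weak-$*$ limit. The sets $U(R,m,\Omega)$ are open, so $\mu$ satisfies the bound of Theorem E.

### No escape of mass

A lattice vector of length less than 1 is isotropic. By Mahler's criterion, the complement of $U(R,0,L_p)$ in $[G]$ is therefore compact for $R<1$. Theorem E with $R\to0$ shows that $\mu$ is a probability measure.

### The classification theorem

Now assume the splitting condition, so that $\mu$ is $T_0(\mathbb Q_p)$-invariant. Put $\mathbb Q_S=\mathbb R\times\mathbb Q_p$. Let $K^p\subset G(\mathbb A_f^p)$ be a compact open subgroup stabilizing $L$. Project $\mu$ to $[G]/K^p$, which is a finite union of arithmetic quotients $\Gamma\backslash G(\mathbb Q_S)$. We use the almost simple case of the theorem of Einsiedler and Lindenstrauss [EL]; see also [Lin, §2.2].

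> Let $G$ be $\mathbb Q$-almost simple and let $T_0$ be a maximal $\mathbb Q_p$-split torus of rank at least 2. Let $\lambda$ be a $T_0(\mathbb Q_p)$-invariant ergodic probability measure on an arithmetic quotient $\Gamma\backslash G(\mathbb Q_S)$. Suppose that (i) $\lambda$ gives mass zero to $\Gamma\mathbf L(\mathbb Q_S)g$ for every proper reductive $\mathbb Q$-subgroup $\mathbf L$ and every $g$, and (ii) some element of $T_0(\mathbb Q_p)$ has positive entropy. Then $\lambda$ is invariant under a subgroup of finite index in $G(\mathbb Q_S)$.

We verify (i) and (ii) for almost every ergodic component of $\mu$. For $m\neq0$, note that $\omega_m$ is a finite smooth measure on the compact $p$-adic manifold $\{Q=m\}\cap L_p$.

### Condition (i)

Let $Q''$ be a quadratic form on $V_p$ not proportional to $Q$. For $m\ne0$, each level set of $Q''$ is $\omega_m$-null, because the quadric $Q=m$ is irreducible. Apply Theorem E to shrinking neighbourhoods of a level set, and take a countable union over $m$, $R\in\mathbb N$ and rational levels. We find that
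$$\mathcal B(Q'')=\{[h]:Q''(h_p^{-1}v)\in\mathbb Q\text{ for some }v\in h_fL\text{ with }Q(v)\ne0\}$$
is $\mu$-null.

Suppose that a component $\lambda$ gives positive mass to $\Gamma\mathbf L(\mathbb Q_S)g$. Some point of this orbit then stays in it under a positive measure subset of $T_0(\mathbb Q_p)$. Since $\Gamma$ is countable, a Zariski dense subset of $g_pT_0g_p^{-1}$ lies in one coset of $\mathbf L$. Hence $g_pT_0g_p^{-1}\subset\mathbf L^\circ$.

The roots of $\mathbf L^\circ$ thus form a proper closed symmetric subsystem of $B_d$. Let $I$ index its short roots $\pm\epsilon_i$. The short roots generate $B_d$, so $I\ne\{1,\dots,d\}$. By closedness, no root $\pm\epsilon_i\pm\epsilon_j$ with $i\in I$ and $j\notin I$ occurs. So the weight spaces for $0$ and $\pm\epsilon_i$ ($i\in I$) span a proper nondegenerate $\mathbf L^\circ$-stable subspace.

It follows that the space of $\mathbf L^\circ$-invariant quadratic forms has dimension at least two. This space is defined over $\mathbb Q$, so it contains a rational form $Q'$ not proportional to $Q$.

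For $h\in\mathbf L(\mathbb Q_S)g$, the form $Q''=Q'\circ h_p$ is $T_0$-invariant, and $[h]\in\mathcal B(Q'')$. The self-adjoint operator of $Q''$ is diagonal in the weight basis and has the same eigenvalues as that of $Q'$. So only countably many forms $Q''$ arise in total. All orbits in question therefore lie in a single $\mu$-null set, which proves (i).

### Condition (ii)

Let $a\in T_0(\mathbb Q_p)$ act by $p$ and $p^{-1}$ on one pair of opposite weight lines, and trivially on the others. Let $Q_1(v)$ be the value of $Q$ on the projection of $v$ to the plane spanned by that pair. Let $K'$ be a principal congruence subgroup for the weight basis, small enough to stabilize $L_p$. Let $B_\infty$ be a small symmetric neighbourhood of 1 in $G(\mathbb R)$, and put
$$B_n=B_\infty\times\bigcap_{|k|\le n}a^kK'a^{-k}.$$
The $p$-components of elements of $B_n$ commute with the projection modulo $p^n$. So they change $Q_1$ on $L_p$ by $O(p^{-n})$.

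Given $y=[h]$, choose $v\in h_fL$ with $m=Q(v)\ne0$ and $c=Q_1(h_p^{-1}v)\notin\{0,m\}$. Then $yB_n\subset U(R,m,\Omega_n)$ for some fixed $R$, where $\Omega_n=\{u\in L_p:|Q_1(u)-c|_p\ll p^{-n}\}$. The map $(Q,Q_1)$ is a submersion above $(m,c)$, so $\omega_m(\Omega_n)\ll_yp^{-n}$. Theorem E gives
$$\mu(yB_n)\ll_yp^{-n/2}\qquad\text{for every }y.\tag{6}$$

Suppose that the components with zero entropy for $a$ have positive total mass. Their normalized average $\lambda$ has zero entropy and satisfies (6). Fix a small $\varepsilon>0$. Choose a compact set $\mathcal K$ with $\lambda(\mathcal K)>1-\varepsilon$ on which (6) is uniform. Shrink $B_\infty$ and $K'$ so that, for $y\in\mathcal K$, the map $b\mapsto yb$ is injective on $B_\infty^2\times\bigcup_{|k|\le1}a^kK'a^{-k}$. The indices $[K':K'\cap a^{\pm1}K'a^{\mp1}]$ are at most $C_1=p^{2(2d+1)^2}$, whatever the level of $K'$.

Partition $\mathcal K$ into finitely many cells, so that any two points of a cell differ by an element of $B_0$. Add the complement of $\mathcal K$ as one more cell. Refine this partition by $a^k$ for $|k|\le n$. Consider an atom in $\mathcal K$ whose itinerary lies outside $\mathcal K$ at exactly $j$ times.

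Let $y$ and $yb$ be points of the atom, with $b\in B_0$. Suppose that $a^{-k}ba^k\in B_0$ and that the itinerary is in $\mathcal K$ at time $k+1$. Injectivity then forces $a^{-k-1}ba^{k+1}\in B_0$. At any other time, this condition splits the displacements into at most $C_1$ cosets. The same holds for negative times. Hence the atom is covered by $C_1^j$ sets $yB_n$ with $y\in\mathcal K$.

By Markov's inequality, the atoms in $\mathcal K$ with $j\le4\varepsilon(2n+1)$ have total mass at least $\frac12$. For small $\varepsilon$ and large $n$, each has mass at most $p^{-n/4}$ by (6). The refined partition thus has entropy at least $(n/8)\log p$. This contradiction proves (ii).

### Conclusion

The image $G(\mathbb Q_S)^+$ of the spin group has no proper subgroup of finite index. So $\mu$ is $G(\mathbb Q_S)^+$-invariant at every level $K^p$. By strong approximation, the $G(\mathbb Q_S)^+$-orbits in $[G]/K^p$ are the images of the $G(\mathbb A)^+$-orbits. Each carries a unique invariant probability measure. Letting $K^p$ shrink shows that $\mu$ is $G(\mathbb A)^+$-invariant. ∎

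## 8. CM points

**Proof of Corollary D.** Take $|\cdot|^2$ to be the majorant attached to a base point of the symmetric domain. Represent a CM point by $g\in G(\mathbb A)$. Its Mumford–Tate torus $T$ preserves $\|\cdot\|$.

The reflex field is $E$, and the reflex norm is $\alpha\mapsto\alpha/\bar\alpha$ up to inversion. By Hilbert 90 it maps the finite ideles of $E$ onto $T(\mathbb A_f)$. By Shimura reciprocity, the uniform measure on the Galois orbit is therefore the image of the packet measure under the proper map from $[G]$ to the Shimura variety.

The split maximal tori for which $L_p$ has an eigenbasis form a compact subset of a homogeneous space of $G(\mathbb Q_p)$. They fall into finitely many orbits under any compact open subgroup. After passing to a subsequence and changing $g_{i,p}$ within the level subgroup, the torus $g_{i,p}^{-1}T_ig_{i,p}$ is therefore constant. Apply Theorem C. ∎

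**Proof of Theorem A.** Let $V$ be the space of trace zero self-adjoint endomorphisms of the symplectic space $\mathbb Q^4$, with $v^2=Q(v)$. Put $L=V\cap M_4(\mathbb Z)$. Then $V$ has signature $(3,2)$, $G=\mathrm{PGSp}_4$, and $\mathcal A_2$ is a connected Shimura variety for $G$.

For a simple CM surface $A$ with CM field $K$, the torus is $T=\{\alpha\in K^\times:\alpha\bar\alpha\in\mathbb G_m\}/\mathbb G_m$. The field $E$ is the reflex field of $K$. It is a primitive quartic CM field, so the pair is admissible. The lattice $\Lambda\cap V^T$ consists of the trace zero elements of $\mathrm{End}(A)\cap K^+$. Thus $X^2$ is comparable to the discriminant of this order.

The four idempotents of $\mathrm{End}(A)\otimes\mathbb Z_p$ split the Tate module into lines, which are paired by the polarization. So $T$ is diagonal in a symplectic basis of the Tate module. Corollary D now gives the theorem over the reflex fields. An orbit over $\mathbb Q$ is an average of such orbits for conjugates of $A$, and these conjugates satisfy the same hypotheses. ∎

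**Proof of Theorem B.** Fix a superspecial principally polarized surface $B_0$. Let $V$ be the space of trace zero Rosati-symmetric elements of $\mathrm{End}^0(B_0)$. It is positive definite of dimension 5. The group $G=\mathrm{SO}(V)$ is the quaternionic unitary similitude group of $B_0$ modulo scalars. By [IKO], the superspecial principally polarized surfaces form a class set $G(\mathbb Q)\backslash G(\mathbb A_f)/K_0$, and the stabilizer of the class $B$ is $\mathrm{Aut}(B)/\pm1$.

Represent the reduction of $A=A_i$ by $g\in G(\mathbb A_f)$. Reduction of endomorphisms embeds the torus $T$ above in this group $G$, and $E$ is again the reflex field. The line $V^T$ lies in $K^+$, so $X^2\gg\mathrm{disc}\,K^+$. We have $\ell\ne p$, since $A$ has ordinary reduction above $p$. Reduction preserves the $p$-adic Tate module, so the splitting condition of Theorem C holds.

Represent $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/E)$ by an idele. By weak approximation we may take it close to 1 at $\ell$. The main theorem of complex multiplication then gives a prime-to-$\ell$ quasi-isogeny between $A$ and $A^\sigma$. It moves the Tate lattices by the element $t\in T(\mathbb A_f)$ attached to $\sigma$ by reciprocity. Reducing the quasi-isogeny shows that $A^\sigma$ reduces to the class $[tg]$. So the distribution of the reductions is the image of the packet measure.

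The similitude factor takes all values in $\mathbb Q_{>0}$ on rational points, and all values in $\widehat{\mathbb Z}^\times$ on the level subgroup. Hence $G(\mathbb Q)G(\mathbb A)^+K_0=G(\mathbb A)$. By Theorem C, the limiting distribution is the image of Haar measure, which is proportional to $1/|\mathrm{Aut}\,B|$.

The total mass is $\sum_B1/|\mathrm{Aut}\,B|=(\ell-1)(\ell^2+1)/5760$ by [HI]. This gives the weights, and part 1 follows. The curve has bad stable reduction exactly when $B$ is a polarized product of elliptic curves. By Eichler's mass formula, these products have mass $\frac12((\ell-1)/24)^2$. Dividing by the total mass gives part 2. ∎

## References

* [ALMW] M. Aka, M. Luethi, Ph. Michel, A. Wieser, *Simultaneous supersingular reductions of CM elliptic curves*, arXiv:2005.01537.
* [Du] W. Duke, *Hyperbolic distribution problems and half-integral weight Maass forms*, Invent. Math. 92 (1988).
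* [EL] M. Einsiedler, E. Lindenstrauss, *On measures invariant under tori on quotients of semisimple groups*, Ann. of Math. 181 (2015), 993–1031.
* [ELMV] M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh, *Distribution of periodic torus orbits and Duke's theorem for cubic fields*, Ann. of Math. 173 (2011).
* [FI] J. Friedlander, H. Iwaniec, *Opera de Cribro*, AMS, 2010.
* [GL1] E. Goren, K. Lauter, *Evil primes and superspecial moduli*, IMRN (2006).
* [GL2] E. Goren, K. Lauter, *A Gross–Zagier formula for quaternion algebras over totally real fields*, arXiv, 2011; Algebra Number Theory 7 (2013).
* [HI] K. Hashimoto, T. Ibukiyama, *On class numbers of positive definite binary quaternion Hermitian forms*, J. Fac. Sci. Univ. Tokyo 27 (1980).
* [HKS] *Equidistribution of toral packets on Hilbert–Kuga–Sato varieties*, arXiv:2612.11052.
* [HP] P. Habegger, F. Pazuki, *Bad reduction of genus 2 curves with CM jacobian varieties*, arXiv:1506.02485.
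* [IKO] T. Ibukiyama, T. Katsura, F. Oort, *Supersingular curves of genus two and class numbers*, Compositio Math. 57 (1986).
* [Kh1] I. Khayutin, *Arithmetic of double torus quotients and the distribution of periodic torus orbits*, arXiv:1510.08481.
* [Kh2] I. Khayutin, *Joint equidistribution of CM points*, Ann. of Math. 189 (2019).
* [Li] Yu. Linnik, *Ergodic Properties of Algebraic Fields*, Springer, 1968.
* [Lin] E. Lindenstrauss, *Recent progress on rigidity properties of higher rank diagonalizable actions and applications*, arXiv:2101.11114.
* [MV] Ph. Michel, A. Venkatesh, *The subconvexity problem for $\mathrm{GL}_2$*, Publ. Math. IHÉS 111 (2010).
* [On] T. Ono, *On the Tamagawa number of algebraic tori*, Ann. of Math. 78 (1963).
* [Sa] F. M. Saettone, *A note on equidistribution on a product of Shimura curves and André–Oort*, arXiv:2606.19933.
* [Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980).
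* [St] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).
* [Zh] S.-W. Zhang, *Equidistribution of CM-points on quaternion Shimura varieties*, IMRN (2005).
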